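# A canonical internal parametrization of supercuspidal L-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaletha attached an L-packet to every supercuspidal parameter of a tame p-adic group, for p prime to the order of the Weyl group. His bijection between the packet and the representations of the centralizer depends on auxiliary choices. We show that the packet has a unique generic member, and we construct a bijection determined by a Whittaker datum. For maximally unramified parameters, which include all those of depth zero, we also prove the categorical equivalence conjectured by Fargues and Scholze and the atomic stability of the packet. No further bound on p is needed.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite and let $G$ be a quasi-split connected reductive $F$-group. Throughout, $G$ splits over a tame extension, and $p$ is odd and prime to the order of the Weyl group $W$. Fix a Whittaker datum $\mathfrak w$, a prime $\ell\ne p$, and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$.

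Let $\varphi:W_F\to{}^LG$ be a supercuspidal (that is, discrete) parameter, with centralizer $S_\varphi$. Put $\widehat Z=Z(\widehat G)^{W_F}$. The group $\bar S_\varphi=S_\varphi/\widehat Z$ is finite. The Kottwitz map $\kappa$ identifies the basic classes $b\in B(G)$ with $X^*(\widehat Z)$, and each such $b$ gives an inner form $G_b$. Write
$$\Pi_\varphi=\bigsqcup_b\Pi_\varphi(G_b)$$
for Kaletha's packet [K]. Write $\Pi^{\rm FS}_\varphi$ for the set of irreducible representations of the groups $G_b(F)$ with Fargues–Scholze parameter $\varphi$ [FS]. Formal degrees are normalized so that the Steinberg representation has degree 1.

The parameter determines an elliptic maximal torus $S$. Call $\varphi$ *maximally unramified* if inertia preserves a system of positive roots of $S$ in $G$. Every depth-zero parameter is maximally unramified.

### Previous results

* Kaletha's internal parametrization depends on a base embedding and on a normalization of intertwining operators for every embedding of $S$ [K, §4.4, Remark 4.5.9]. Solleveld–Xu [SX] and Abe–Ohara [AO] show that the choices can be made with additional good properties. A parametrization determined by $\mathfrak w$ is listed as an open problem in [SX], already in depth zero.
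* Uniqueness of the generic member is proved in depth zero in [K]. For $p$ large in terms of $G$ and the ramification of $F$, Fintzen–Kaletha–Spice [FKS] obtain a character formula. It controls genericity, and gives stability and the endoscopic identities for $s\in\widehat S$.
* Fu [Fu] shows that a nonempty $\Pi^{\rm FS}_\varphi$ supports some nonzero stable virtual character. Kazhdan–Varshavsky [KV2] obtain an endoscopic decomposition.
* Cotner–Feng [CF] compare the Kaletha and Fargues–Scholze parameters, without enhancements (see §2).
* Fargues and Scholze conjecture that their spectral action $\rho\mapsto\rho*\pi$ on a generic member parametrizes $\Pi^{\rm FS}_\varphi$ [FS, Conjecture X.2.2]. Forms of this are known for tori, for $\mathrm{GL}_n$, and for several groups with an endoscopic classification; see for example [Zo, AL, Ha, BHN]. For unramified groups and tame parameters, Zhu [Zh] proves a categorical equivalence for his own spectral action. Its agreement with that of [FS] is, to my knowledge, open (cf. [GHILZ] and [CF, §1.2]).

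Mishra [Mi] treats tame supercuspidal representations by a different route, through unipotent data.

### New results

Kaletha's construction factors through a twisted Levi subgroup $G^0$. It uses a parameter $\varphi^0$ for $G^0$, of depth zero up to a twist, with $S_{\varphi^0}=S_\varphi$. Yu's construction gives a bijection $\mathrm{Yu}:\Pi_{\varphi^0}\to\Pi_\varphi$.

**Theorem A.** *Let $\varphi$ be any supercuspidal parameter.*

1. *$\Pi_\varphi(G)$ has exactly one $\mathfrak w$-generic member $\pi_{\mathfrak w}$. It equals $\mathrm{Yu}(\pi^0)$ for a generic representation $\pi^0$ of a quasi-split $G^0\subset G$. The pair $(G^0,\pi^0)$ is unique up to $G(F)$-conjugacy.*
2. *For $\rho\in\operatorname{Irr}(S_\varphi)$, the object $\rho*\pi^0$ is a shift of an irreducible representation. Ignoring the shift, the formula*
$$\pi_\rho=\mathrm{Yu}(\rho*\pi^0)$$
*defines a bijection $\operatorname{Irr}(S_\varphi)\to\Pi_\varphi$. It involves no further choices and is natural for isomorphisms of $(G,\mathfrak w)$.*
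3. *We have $\pi_1=\pi_{\mathfrak w}$ and $\deg\pi_\rho=\dim\rho\cdot\deg\pi_{\mathfrak w}$. The representation $\pi_\rho$ lives on the $G_b$ for which $\widehat Z$ acts on $\rho$ by $\kappa(b)$.*

Call a family $(\Theta_b)$ of virtual characters *stable* if $e(G_b)\Theta_b(\gamma)$ depends only on the stable class of the strongly regular element $\gamma$, and not on $b$. Here $e$ is the Kottwitz sign.

**Theorem B.** *Suppose that $\varphi$ is maximally unramified or, more generally, that $\Pi_\varphi=\Pi^{\rm FS}_\varphi$.*

1. *We have $\rho*\pi_{\mathfrak w}=\pi^\rho[n_\rho]$ with $\pi^\rho$ irreducible and $n_\rho$ even. The map $\rho\mapsto\pi^\rho$ is a bijection $\operatorname{Irr}(S_\varphi)\to\Pi_\varphi$ with the properties in A(3).*
2. *Let $C_\varphi$ be the component of $\varphi$ in the stack of parameters. The spectral action on the Whittaker sheaf is an equivalence*
$$\operatorname{Perf}(C_\varphi)\xrightarrow{\ \sim\ }D_{\rm lis}^{C_\varphi}(\operatorname{Bun}_G,\overline{\mathbb Q}_\ell)^\omega .$$
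3. *For every representation $V$ of ${}^LG$ there is a $W_F$-equivariant isomorphism*
$$T_V(\pi^\rho[n_\rho])\cong\bigoplus_{\rho'}\pi^{\rho'}[n_{\rho'}]\boxtimes\operatorname{Hom}_{S_\varphi}(\rho',\rho\otimes(V\circ\varphi)).$$
4. *The family $\sum_\rho\dim\rho\cdot\Theta_{\pi^\rho}$ is stable. On each $G_b$ it spans the stable linear combinations of $\Pi_\varphi(G_b)$.*
5. *If $\widehat Z$ is finite, there is an $N$, depending only on $\Pi_\varphi$, such that all $n_\rho$ vanish when $\ell\equiv-1\pmod N$.*

For these parameters, this proves Conjecture X.2.2 of [FS] except for t-exactness, and proves all of it for the primes in (5).

**Theorem C.** *Let $\varphi$ be any supercuspidal parameter, and suppose that the family $S\Theta_\varphi$ of §2 is stable. (By [FKS] this holds for large $p$.) Then $\Pi_\varphi$ is a single orbit under the Hecke operators. In particular, the Fargues–Scholze parameter is constant on $\Pi_\varphi$, and on each $G_b$ the stable combinations of $\Pi_\varphi(G_b)$ form a line.*

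**What is not proved.** I do not prove the endoscopic identities for noncentral $s$, nor that the new bijections belong to Kaletha's family of bijections. I do not prove independence of the fixed coefficient identification, or that $\pi_\rho=\pi^\rho$ in positive depth. The field has characteristic zero. The groups $G_b$ include all inner forms when $Z(G)$ is connected; see [K2] for the passage to general rigid inner forms. Except for A(1), the theorems use the preprint [CF].

**Method.** Each Hecke orbit gives a stable combination of characters with *positive* coefficients (§3). Every such combination of members of $\Pi_\varphi(G)$ contains the generic member (§§4–6). So there is only one orbit, and a count of formal degrees shows that it is free (§7).

## 2. Results used

**Kaletha's packets.** The parameter gives a torus $S$, a character $\theta$ of $S(F)$, and a stable class of elliptic embeddings $j:S\to G_b$. We use the canonical $\chi$-data $\chi''$ of [K, §4.2]. Each $j$ gives a supercuspidal representation $\pi_j$ of finite length, with set of constituents $[\pi_j]$, and $\Pi_\varphi(G_b)=\bigcup_j[\pi_j]$. Two such sets are equal if the pairs $(jS,j_*\theta)$ are conjugate, and are disjoint otherwise.

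The pair determines twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G_b$, with $jS$ maximally unramified in $G^0$. It defines a parameter $\varphi^i$ and a packet for each $G^i$. Yu's construction gives choice-free bijections between the sets $[\pi_j^{G^i}]$ [K, Corollary 3.4.7].

Fix $j:S\to G$. For every $i$, the classes of embeddings into the groups $G^i_\beta$, with $\beta$ basic, are indexed by $B(S)$. The stabilizer of $\theta$ in the Weyl group does not depend on $i$ [K, Lemma 3.4.5]. Hence, as in [K, §4.4], these bijections combine to a bijection
$$\mathrm{Yu}:\Pi_{\varphi^0}\to\Pi_\varphi$$
lying over $B(G^0)_{\rm bas}\to B(G)_{\rm bas}$. The canonical L-embedding identifies $S_{\varphi^0}$ with $S_\varphi$.

Let $\delta(\pi)$ be the multiplicity of $\pi$ in $\bigoplus_j\pi_j$, summed over rational classes of embeddings. Put $S\Theta_\varphi=\sum\delta(\pi)\Theta_\pi$. The number $\delta(\pi)$ is preserved by $\mathrm{Yu}$. It is the dimension of the representation attached to $\pi$ by any of Kaletha's bijections [K, §4.6]. Together with Ohara's formal degree formula [Oh], this gives
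$$\sum_{\pi\in\Pi_\varphi(G)}\delta(\pi)^2=|\bar S_\varphi|,\qquad \deg(\pi)/\delta(\pi)\ \text{ is constant on }\Pi_\varphi. \tag{2.1}$$

When $d=0$ we use the following [K, Lemma 4.2.1, Proposition 2.3.2, §4.5, Appendix H].

**(G0)** There is a unique $\mathfrak w$-generic member, and it has $\delta=1$. If the vertex of $jS$ is absolutely special, every member of $[\pi_j]$ is generic for some Whittaker datum.

**The comparison theorem** [CF, Theorem 1.1.1]. A supercuspidal representation has discrete Fargues–Scholze parameter if and only if it is non-singular, that is, lies in one of Kaletha's packets. In that case the two parameters are conjugate on inertia. They are conjugate on $W_F$ if the torus is maximally unramified.

Being maximally unramified depends only on $\varphi|_{I_F}$. Indeed, $\widehat S$ is the centralizer of $\operatorname{Cent}(\varphi(I_F))^\circ$ in $\operatorname{Cent}(\varphi(P_F))$ [K1, Lemma 5.2.2]. Therefore
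$$\Pi_\varphi=\Pi_\varphi^{\rm FS}\quad\text{if $\varphi$ is maximally unramified.}\tag{2.2}$$

**The trace formula.** Normalize $T_V$ so that it increases $\kappa$ by the character through which $\widehat Z$ acts on $V$. Let $\gamma\in G(F)$ be strongly regular elliptic, with centralizer $T$. Its stable conjugates $\gamma_\beta\in G_b(F)$ are indexed by $\beta\in B(T)=X_*(T)_{W_F}$.

Let $A=(A_b)$ be a family of virtual representations with discrete Fargues–Scholze parameters. Put $A^\gamma(\beta)=e(G_b)\Theta_{A_b}(\gamma_\beta)$. Then [HKW, Theorem 6.5.2], applied to each $G_b$, says
$$(T_VA)^\gamma(\beta)=\sum_{\nu\in X_*(T)}\dim V[\nu]\cdot A^\gamma(\beta-\nu).\tag{2.3}$$

For supercuspidal $\pi$, the constant term of the local character expansion is $(-1)^{\operatorname{rk}_F(G_b)_{\rm der}}\deg\pi$ [HC, Ro]. Take $\gamma=\exp(t^2X)$ in (2.3) and compare the terms independent of $t$. With $\deg$ extended additively, we get
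$$\deg(T_V\pi)=\dim V\cdot\deg\pi.\tag{2.4}$$

**Stability.** For combinations of supercuspidal characters, stability on elliptic elements implies stability [Ar, Theorems 6.1, 6.2]. On a quasi-split Lie algebra, the Fourier transform preserves stable distributions [W2, Corollaire 1.6].

## 3. Hecke orbits

We recall the following from [FS, Corollary X.1.3, §X.2]. The component $C_\varphi$ consists of the unramified twists of $\varphi$ by $\widehat Z^\circ$. The summand $\mathcal D=D_{\rm lis}^{C_\varphi}(\operatorname{Bun}_G)$ is a module over $\operatorname{QCoh}(C_\varphi)$, and the bundle attached to $V$ acts as $T_V$. The category $\mathcal D$ is the product of the derived categories of certain supercuspidal Bernstein blocks of the groups $G_b(F)$.

**Lemma 3.1.** *The category $\operatorname{Rep}(S_\varphi)$ acts monoidally on the semisimple category of finite sums of shifts of members of $\Pi^{\rm FS}_\varphi$. Compatibly with Weil actions,*
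$$T_V\pi\cong\bigoplus_\rho(\rho*\pi)\boxtimes\operatorname{Hom}_{S_\varphi}(\rho,V\circ\varphi).$$

*Proof.* Let $R=\mathcal O(C_\varphi)$. Then $\operatorname{Spec}R$ is a quotient of $\widehat Z^\circ$ by a finite group. The stack $C_\varphi$ is a gerbe over it, with fibre $BS_\varphi$ at $\varphi$.

Each block in $\mathcal D$ is the module category of an Azumaya algebra over its centre $\mathfrak Z$ (see [AO, §3]). The map $\operatorname{Spec}\mathfrak Z\to\operatorname{Spec}R$ is equivariant for unramified twists. These act transitively with finite stabilizers on both sides, so the map is finite étale.

Thus the fibre $\overline{\mathcal D}=\mathcal D\otimes_R\mathbb C$ at $\varphi$ is a product of copies of $D(\mathbb C)$ indexed by $\Pi^{\rm FS}_\varphi$. It is a module over $\operatorname{QCoh}(BS_\varphi)$. Finite-dimensional representations are dualizable, so they preserve its compact objects. The forgetful functor $\overline{\mathcal D}\to\mathcal D$ is $\operatorname{QCoh}(C_\varphi)$-linear and sends the generator indexed by $\pi$ to $\pi$. This gives the formula. ∎

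The functors $\rho*$ and $\rho^\vee*$ are adjoint. Every $\rho$ occurs in some $V$, so $\rho*$ increases $\kappa$ by $\rho|_{\widehat Z}$. The *Hecke orbit* of $\pi$ is the set of members occurring, up to shift, in some $\rho*\pi$. The orbits partition $\Pi_\varphi^{\rm FS}$.

The next proof uses the regular representation to produce a stable character, as in [Fu].

**Proposition 3.2.** *Let $\mathcal O=\bigsqcup_b\mathcal O_b$ be a Hecke orbit.*

1. *Each $\mathcal O_b$ is finite and nonempty. For $\pi,\pi'\in\mathcal O$ there is a unique $n$ such that $\pi'[n]$ occurs in some $\rho*\pi$, and $n$ is even.*
2. *The family $\sum_{\pi\in\mathcal O}\deg(\pi)\Theta_\pi$ is stable. On each $G_b$ it spans the stable combinations of $\mathcal O_b$.*
3. *Let $\pi_0\in\mathcal O_1$, and suppose that $\sum_{\pi\in\mathcal O_1}(\deg\pi/\deg\pi_0)^2=|\bar S_\varphi|$. Then $\rho\mapsto\rho*\pi_0$ is, up to shifts, a bijection $\operatorname{Irr}(S_\varphi)\to\mathcal O$. Moreover $\deg(\rho*\pi_0)=\dim\rho\cdot\deg\pi_0$.*

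*Proof.* Let $\mathrm{Reg}$ be the regular representation of $\bar S_\varphi$. For $\pi\in\mathcal O_b$, the set $\mathcal O_b$ consists of the constituents of $\mathrm{Reg}*\pi$, so it is finite. Every character of $\widehat Z$ occurs in some $\rho$, and $\rho*\pi\neq0$ because $\rho^\vee*\rho*\pi$ contains $\pi$. So every $\mathcal O_b$ is nonempty.

The set of $n$ such that $\pi[n]$ occurs in $\mathrm{Reg}*\pi$ is finite. It is closed under addition, since $\mathrm{Reg}\otimes\mathrm{Reg}$ is a multiple of $\mathrm{Reg}$. Hence it is $\{0\}$. By adjunction, this proves the uniqueness in (1). Fix $\pi_0\in\mathcal O_1$, and let $\tilde\pi=\pi[n_\pi]$ be the shift of $\pi$ that occurs in some $\rho*\pi_0$. Finite sums of the $\tilde\pi$ are preserved by $\operatorname{Rep}(S_\varphi)$.

Define positive integers $m(\pi)$ by
$$\Sigma=\sum_\rho\dim\rho\cdot(\rho*\pi_0)=\sum_{\pi\in\mathcal O}m(\pi)\tilde\pi .$$
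Only finitely many $\rho$ contribute on each $G_b$. For every representation $\sigma$ of $S_\varphi$ we have $\sigma*\Sigma=\dim\sigma\cdot\Sigma$. Extending $m$ additively, adjunction gives $m(\sigma*\tilde\pi)=\dim\sigma\cdot m(\pi)$.

Put $u(\pi)=(-1)^{n_\pi}\deg(\pi)/m(\pi)$. By (2.4),
$$u(\pi)=\sum_{\pi'}\frac{[T_V\tilde\pi:\tilde\pi']\,m(\pi')}{\dim V\cdot m(\pi)}\,u(\pi'),$$
and the coefficients sum to 1. Choose a representation $V_0$ of $\widehat G/\widehat Z$ containing $\mathrm{Reg}$. For $V=V_0$, every $\pi'$ on the same group as $\pi$ has positive coefficient. By the maximum principle, $u$ is constant on each $\mathcal O_b$. Taking $V$ irreducible with arbitrary central character shows that $u$ is constant on $\mathcal O$. Hence all $n_\pi$ are even, and
$$m(\pi)/m(\pi_0)=\deg\pi/\deg\pi_0.\tag{3.1}$$

For (2), formula (2.3) shows that $\Sigma^\gamma(\beta)$ is the average of $\Sigma^\gamma(\beta-\nu)$ over the weights $\nu$ of $V$. Take $V$ to be the adjoint representation. The coroots generate the kernel of $B(T)\to X^*(\widehat Z)$, which is finite because $T$ is elliptic. The maximum principle shows that $\Sigma^\gamma$ is constant on the cosets of this kernel. Taking other irreducible $V$ shows that it is constant. So $\Sigma$ is stable on elliptic elements, and hence stable.

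Conversely, let $A$ be a stable combination of $\mathcal O_b$. Supercuspidal characters are linearly independent on the elliptic set, so (2.3) gives $T_{V_0}A=\dim V_0\cdot A$. The matrix of $T_{V_0}$ on $\mathcal O_b$ has positive entries, and $m$ is a positive eigenvector for this eigenvalue. By Perron–Frobenius, $A$ is proportional to $\Sigma_b$.

For (3), adjunction gives
$$\sum_{\pi\in\mathcal O_1}m(\pi)^2=\dim\operatorname{End}(\mathrm{Reg}*\pi_0)=|\bar S_\varphi|\,m(\pi_0).$$
By (3.1) and the hypothesis, $m(\pi_0)=1$. So $\pi_0$ occurs in $\rho*\pi_0$, for $\rho$ irreducible, only when $\rho$ is trivial. It follows that
$$\dim\operatorname{Hom}(\rho*\pi_0,\rho'*\pi_0)=\dim\operatorname{Hom}_{S_\varphi}(\rho,\rho').$$
This gives the bijection. The degree formula follows from (3.1). ∎

## 4. The Fourier transform of one step of Yu's construction

Put $\mathfrak g=\operatorname{Lie}G_{\rm der}$. For a twisted Levi subgroup $M$, possibly $G$ itself, put $\mathfrak m=\operatorname{Lie}(M\cap G_{\rm der})$. Moy–Prasad groups $M_{y,a}$ with $a>0$ are taken in $M\cap G_{\rm der}$. They lift isomorphically to $G_{\rm sc}$. Under our hypothesis on $p$, all maximal tori are tame, and $M_{0+}=\bigcup_yM_{y,0+}$ is the set of topologically unipotent elements of $(M\cap G_{\rm der})(F)$.

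Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathcal O_F$. We write $\doteq$ for equality up to a positive constant, and $\operatorname{Av}$ for averaging under conjugation.

### 4.1. A substitute for the logarithm

We use a variant of the quasi-logarithms in [BKV, Appendix C].

**Lemma 4.1.** *There are an invariant form on $\mathfrak g$ and a $G_{\rm ad}$-equivariant $F$-morphism $\lambda:G_{\rm sc}\to\mathfrak g$ with the following properties, for $a,b>0$.*

1. *The lattices $\mathfrak g_{y,t}$ and $\mathfrak g_{y,(-t)+}$ are dual for $\psi\langle\ ,\ \rangle$.*
2. *$\lambda$ maps $M_{y,a}$ bijectively onto $\mathfrak m_{y,a}$ and induces the Moy–Prasad isomorphisms. It gives a homeomorphism $M_{0+}\to\mathfrak m_{0+}$ respecting Haar measures and stable conjugacy.*
3. *For $g\in G_{y,a}$ and $h\in G_{y,b}$, the element $\lambda(gh)-\lambda(g)-\lambda(h)$ lies in $\mathfrak g_{y,a+b}$. If $a=b$, it is congruent to $\frac12[\lambda g,\lambda h]$ modulo $\mathfrak g_{y,3a}$.*
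4. *If $g\in M_{y,0+}$, $h\in G_{y,a}$ and $\lambda(h)\in\mathfrak m^\perp$, then $\lambda(gh)-\lambda(g)\in\mathfrak m^\perp+\mathfrak g_{y,2a}$.*

*Proof.* For each simple factor of the split form of $G_{\rm sc}$, choose a representation over $\mathbb Z_p$ as follows. In type $A$, take the standard representation plus its dual. In type $D_4$ and the exceptional types, take the adjoint representation. Otherwise take the standard representation. Let $E$ be the direct sum.

The trace form of $E$ is nondegenerate on $\mathfrak g$ modulo $p$, since $p\nmid|W|$. This gives (1) and an integral orthogonal projection $\mathrm{pr}:\operatorname{End}E\to\mathfrak g$. Put
$$\lambda(g)=\mathrm{pr}\big(\tfrac12(g-g^{-1})\big).$$
The class of $E$ is invariant under all automorphisms, so the form and $\lambda$ descend to $F$.

It suffices to check the congruences over a tame splitting field. There $y$ defines a multiplicative filtration of $\operatorname{End}E$, which $\mathrm{pr}$ preserves. Checking on root groups and on the torus gives $g\equiv1+\lambda(g)$ modulo depth $2a$, for $g\in G_{y,a}$. Expanding products gives (3). In (4), the difference is $\mathrm{pr}\frac12(g\lambda(h)+\lambda(h)g^{-1})$ modulo depth $2a$, and this has no $Z(M)^\circ$-invariant component.

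By equivariance, $\lambda$ maps $M_{y,a}$ into $\mathfrak m$. By (3) and successive approximation, it maps $M_{y,a}$ bijectively onto $\mathfrak m_{y,a}$, and cosets onto cosets.

For injectivity on $M_{0+}$, fix $X$. The set of $y$ with $X\in\mathfrak m_{y,0+}$ is convex. The preimage of $X$ in $M_{y,0+}$ is locally constant on this set, hence constant. The same holds over tame extensions, so stable conjugacy is respected. ∎

The same formula induces a Springer isomorphism on each reductive quotient.

We identify $M_{0+}$ with $\mathfrak m_{0+}$ through $\lambda$, and put $\hat f(X)=\int f(Y)\psi(-\langle X,Y\rangle)\,dY$. For a virtual character $D$ of $M(F)$, let $\Phi_D$ be the Fourier transform of $D\cdot1_{\mathfrak m_{0+}}$. Write $\Phi_\pi$ when $D=\Theta_\pi$. By [HC, Theorem 4.4], $\Phi_D$ is a locally integrable function, locally constant on the regular semisimple set.

### 4.2. The last step of Yu's construction

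After inducing in stages, the last step of [Yu] has the following form. We are given:

* a twisted Levi subgroup $G'\subset G$ with $Z(G')/Z(G)$ anisotropic;
* a point $x$ of its building, with stabilizer $K'\subset G'(F)$;
* a generic character $\phi$ of $G'(F)$ of depth $r>0$;
* a representation $\tau'$ of $K'$ on which $G'_{x,r}$ acts by $\phi$, such that $\pi'=\text{c-Ind}\,\tau'$ is irreducible.

On $G'_{x,r}$ we have $\phi=\psi\langle\Gamma,\lambda(\cdot)\rangle$. Here $\Gamma$ is central in $\mathfrak g'$, and $d\alpha(\Gamma)$ has valuation $-r$ for every root $\alpha$ outside $G'$.

Put $s=r/2$ and $\mathfrak n=\mathfrak g'^\perp$. Let $J$ and $J_+$ be the groups corresponding to $\mathfrak g'_{x,r}\oplus\mathfrak n_{x,s}$ and $\mathfrak g'_{x,r}\oplus\mathfrak n_{x,s+}$. Let $\omega$ be the Weil–Heisenberg representation of $K'\ltimes J$. Then
$$\pi=\text{c-Ind}_{K'J}^{G(F)}(\tau'\otimes\omega).$$
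The sign characters of [FKS], and characters of $G(F)$ trivial on $G_{\rm sc}(F)$, are trivial on the topologically unipotent elements considered here. We therefore ignore them.

Put $U_\Gamma=\Gamma+\bigcup_y\mathfrak g'_{y,(-r)+}$. Let $\mathfrak c=\mathfrak g/\!/G$ and $\mathfrak c'=\mathfrak g'/\!/G'$.

**Lemma 4.2.** *Let $\Gamma_i$ represent the rational classes in the stable class of $\Gamma$. The map*
$$\bigsqcup_iG(F)\times^{G_{\Gamma_i}(F)}U_{\Gamma_i}\to\mathfrak g(F)$$
*is an open embedding onto the preimage of a compact open set $\mathfrak c_\Gamma\subset\mathfrak c(F)$. The map $\mathfrak c'\to\mathfrak c$ identifies the analogous set $\mathfrak c'_\Gamma$ with $\mathfrak c_\Gamma$. Both Jacobians have constant absolute value.*

*Proof.* Take a Cartan subalgebra $\mathfrak t\ni\Gamma$. Let $\mathfrak c_\Gamma$ and $\mathfrak c'_\Gamma$ be the sets of rational points in the images of $\Gamma+\mathfrak t(\bar F)_{(-r)+}$. An element of $W$ that carries one point of this coset to another fixes the residue of $\Gamma$. By genericity it lies in the Weyl group of $G'$.

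Hence an element over $\mathfrak c_\Gamma$ is uniquely the sum of a geometric conjugate of $\Gamma$ and a commuting element of depth greater than $-r$. By uniqueness both summands are rational, and depth is compatible with tame extensions [AD]. This gives the bijections. The Jacobians are products of values $d\alpha(X)$ with $\alpha$ outside $G'$, and these have valuation $-r$. ∎

The next statement is in the spirit of the expansions of Kim–Murnaghan and Spice [KM, Sp]. We need it on all of $G_{0+}$ and without an exponential map. Passing to a nearby point of the building is a device also used in [Fi].

**Proposition 4.3.** *The function $\Phi_\pi$ is supported on the conjugates of $U_\Gamma$, the function $\Phi_{\pi'}$ is supported on $U_\Gamma$, and $\Phi_\pi\doteq\Phi_{\pi'}$ on $U_\Gamma$.*

*Proof.* Let $f$ and $f'$ be the characters of $\tau'\otimes\omega$ and $\tau'$, restricted to topologically unipotent elements and extended by zero. Let $dX'$ be Haar measure on $\mathfrak g'$, viewed as a measure on $\mathfrak g$. We first prove
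$$\hat f\,dX\doteq\operatorname{Av}_J(\hat f'\,dX').\tag{4.1}$$

*Step 1: passage to a pro-$p$ group.* Choose $y$ very close to $x$, in the interior of a chamber of the building of $G'$. Put $P=G'_{y,0+}$. Every element of the support of $f'$ is $K'$-conjugate into $P$. Hence $f'=\operatorname{Av}_{K'}h'$, where
$$h'=f'\cdot1_P/\operatorname{Av}_{K'}1_P .$$
The function $h'$ transforms by $\phi$ under $G'_{x,r}$. In particular it is invariant under $G'_{y,r+}$.

*Step 2: the Weil representation.* Put $\mathsf V=J/J_+$ and $\zeta(j)=\psi\langle\Gamma,\lambda(j)\rangle$. By Lemma 4.1(3), the map $j\mapsto(\bar j,\zeta(j))$ induces a $K'$-equivariant special isomorphism to the Heisenberg group of $\mathsf V$. Two such isomorphisms differ by conjugation by a vector in $\mathsf V^{K'}$. So we may use this one to compute $\omega$.

The image $\mathsf V_1\subset\mathsf V$ of $\mathfrak n_{y,s+}$ is isotropic, and $\mathsf V_1^\perp$ is the image of $\mathfrak n_{y,s}$. The group $P$ acts trivially on $\mathsf V_1^\perp/\mathsf V_1$. Let $J_1\subset J$ be the preimage of $\mathsf V_1$. By [Gé, Theorem 2.4(b)], $P$ acts on the $(J_1,\zeta)$-eigenspace of $\omega$ by a quadratic character. This character is trivial because $P$ is pro-$p$.

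By Frobenius reciprocity and a dimension count, $\operatorname{Ind}_{P\ltimes J_1}^{P\ltimes J}(1\ltimes\zeta)$ is a multiple of $\omega$. Therefore
$$f\doteq\operatorname{Av}_{K'}\operatorname{Av}_Jh,\qquad h(kj)=h'(k)\zeta(j)\quad(k\in P,\ j\in J_1),$$
where $h$ is zero outside $PJ_1=PG_{y,s+}$.

*Step 3: Fourier transform.* Every element of $PJ_1$ can be written as $kj$ with $k\in P$ and $\lambda(j)\in\mathfrak n_{y,s+}$. By Lemma 4.1(4), on the Lie algebra we have $h=h'\otimes1_{\mathfrak n_{y,s+}}$. Thus
$$\hat h\doteq\hat h'\otimes1_{\mathfrak n_{y,-s}}.$$
Here $\hat h'$ is invariant under $\mathfrak g'_{y,0}$ and supported on $\Gamma+\mathfrak g'_{y,(-r)+}$.

Let $A$ be a coset of $\mathfrak g'_{y,0}$ in this set. Let $J_y\subset J$ correspond to $\mathfrak g'_{y,r}\oplus\mathfrak n_{y,s}$. For $j\in J_y$ and $X\in\mathfrak g_{y,-r}$ we have $\operatorname{Ad}(j)X\equiv X+[\lambda j,X]$ modulo $\mathfrak g_{y,0}$. So conjugation defines a map
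$$J_y\times^{G'_{y,r}}A\to A+\mathfrak n_{y,-s}.$$
It is surjective by successive approximation, because $\operatorname{ad}\Gamma:\mathfrak n_{y,t}\to\mathfrak n_{y,t-r}$ is bijective. By Lemma 4.2 it is injective and its Jacobian has constant absolute value. Hence $\hat h\,dX\doteq\operatorname{Av}_{J_y}(\hat h'\,dX')$. Averaging proves (4.1). It also shows that $\hat f'$, and so $\Phi_{\pi'}$, is supported on $U_\Gamma$.

*Step 4: induction.* As distributions, $\Phi_\pi$ and $\Phi_{\pi'}$ are the sums of the conjugates of $\hat f$ and $\hat f'$ over $G(F)/K'J$ and $G'(F)/K'$. By admissibility, only finitely many terms are nonzero on a given test function. So (4.1) gives
$$\int\Phi_\pi\,\xi\doteq\int_{G(F)/G'(F)}\int_{U_\Gamma}\Phi_{\pi'}(X)\,\xi(\operatorname{Ad}(g)X)\,dX\,dg .$$
To justify the rearrangement, note that by Lemma 4.2 only a compact set of $g$ contributes, modulo $G'(F)$. On such a set there are only finitely many functions $\xi\circ\operatorname{Ad}(g)$. Lemma 4.2 now gives the proposition. ∎

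## 5. The generic member

Let $M$ be quasi-split. A Whittaker datum corresponds to a regular nilpotent $M(F)$-orbit $\mathcal N$. The coefficient $c_{\mathcal N}(\pi)$ in the local character expansion is nonnegative, and it is positive exactly when $\pi$ is generic for that datum [MW]. Let $\mathcal K\subset\mathfrak m(F)$ be a Kostant section through a point of $\mathcal N$. It maps bijectively to $(\mathfrak m/\!/M)(F)$. Write $X_a\in\mathcal K$ for the point over $a$.

**Lemma 5.1.** *For compactly induced supercuspidal $\pi$, we have $c_{\mathcal N}(\pi)\doteq\int\Phi_\pi(X_a)\,da$.*

*Proof.* The set $\mathcal V=\operatorname{Ad}M(F)\cdot\mathcal K$ is open and stable under multiplication by squares. It maps submersively to $(\mathfrak m/\!/M)(F)$, and each fibre is one orbit.

Choose $\xi\in C_c^\infty(\mathcal V)$, nonnegative and not identically zero on $\mathcal N$. Its fibre integral $I(a)$ is locally constant, and $I(0)>0$. Put $\xi_t(X)=\xi(t^2X)$. Then
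$$\int\Phi_\pi\,\xi_t=|t|^{-\dim\mathcal N}\int\Phi_\pi(X_a)\,I(t^2\cdot a)\,da .$$
The support of $\Phi_\pi$ has bounded image in $\mathfrak m/\!/M$. So for small $t$ we may replace $I(t^2\cdot a)$ by $I(0)$.

For small $t$ the left side is also computed by the local character expansion. The change of coordinates $\lambda\circ\exp$ is the identity to first order, so it leaves $\hat\xi_t$ unchanged. The only nilpotent orbit meeting $\mathcal V$ is $\mathcal N$. Hence the left side is a positive constant times $c_{\mathcal N}(\pi)|t|^{-\dim\mathcal N}I(0)$. ∎

Return to §4.2, with $\mathcal K$ attached to $\mathfrak w$. The point of $\mathcal K$ over the image of $\Gamma$ has a Jordan decomposition $\Gamma_{\mathfrak w}+N'$. Here $\Gamma_{\mathfrak w}$ is stably conjugate to $\Gamma$, and $N'$ is regular nilpotent for its centralizer $G'_{\mathfrak w}$. Thus $G'_{\mathfrak w}$ is quasi-split, and $N'$ gives it a Whittaker datum $\mathfrak w'$ and a Kostant section $\mathcal K'$.

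**Lemma 5.2.** *For regular semisimple $a\in\mathfrak c_\Gamma=\mathfrak c'_\Gamma$, the points $X_a\in\mathcal K$ and $X'_a\in\mathcal K'\cap U_{\Gamma_{\mathfrak w}}$ are $G(F)$-conjugate.*

*Proof.* Write $X'_a=\Gamma_{\mathfrak w}+Y$, and put $X(t)=\Gamma_{\mathfrak w}+t^2Y$ for $0<|t|\le1$. All these elements have the same centralizer $T$. The element $X(t)$ is $G'_{\mathfrak w}(F)$-conjugate to a point of $\mathcal K'$, and that point tends to $\Gamma_{\mathfrak w}+N'\in\mathcal K$ as $t\to0$. Since $\operatorname{Ad}G(F)\cdot\mathcal K$ is open, $X(t)$ is conjugate into $\mathcal K$ for small $t$.

By [Ko, Theorem 5.1], the obstruction in $H^1(F,T)$ to conjugating a regular $X\in\mathfrak t(F)$ into $\mathcal K$ is computed by the transfer factors $\Delta_I\Delta_{II}$. In particular, it does not change if each $d\alpha(X)$ is multiplied by a square in $F_{\pm\alpha}^\times$. The ratio $d\alpha(X(t))/d\alpha(X(1))$ is $t^2$ for roots of $G'_{\mathfrak w}$, and is a principal unit of $F_{\pm\alpha}$ for the others. Both are squares. So $X(1)$ is conjugate into $\mathcal K$. ∎

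Proposition 4.3 and Lemmas 4.2, 5.1 and 5.2 give the following criterion. For toral representations compare [DR].

**Proposition 5.3.** *If $\Gamma$ is not $G(F)$-conjugate to $\Gamma_{\mathfrak w}$, then $\pi$ is not $\mathfrak w$-generic. If $\Gamma=\Gamma_{\mathfrak w}$, then $\pi$ is $\mathfrak w$-generic if and only if $\pi'$ is $\mathfrak w'$-generic.*

*Proof of Theorem A(1).* We use induction on $d$. The case $d=0$ is (G0).

For $d\ge1$, the generic element of the last step can be taken to be $j(\Gamma)$, for one element $\Gamma\in\operatorname{Lie}S$ independent of $j$. The members of $\Pi_\varphi(G)$ for which $j(\Gamma)$ is conjugate to $\Gamma_{\mathfrak w}$ are exactly those obtained from $\Pi_{\varphi^{d-1}}(G'_{\mathfrak w})$. Proposition 5.3 and induction give existence and uniqueness of $\pi_{\mathfrak w}$. They also show that $G^0$ is quasi-split, that $\pi^0$ is generic, and that
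$$\delta(\pi_{\mathfrak w})=1.\tag{5.1}$$
Finally, $\pi_{\mathfrak w}$ determines $(jS,j_*\theta)$ up to conjugacy, and hence $(G^0,\pi^0)$. ∎

## 6. Positive stable combinations contain the generic member

We begin with a lemma on Green functions. Combining the Fourier transform with descent in this setting follows Kazhdan–Varshavsky [KV1].

Let $M$ be a twisted Levi subgroup of $G_{\rm sc}$ with anisotropic centre. A *pair* $(x,\mathsf T)$ consists of a vertex $x$ and an anisotropic maximal torus $\mathsf T$ of the connected reductive quotient $\mathsf M_x$ over the residue field $\mathsf k$. Let $q_{x,\mathsf T}$ be the Green function $Q_{\mathsf T}$ on the nilpotent cone, inflated to $\mathfrak m_{x,0}$ and extended by zero. We use three standard facts.

**(a)** The function $q_{x,\mathsf T}$ is cuspidal, meaning that its non-elliptic regular orbital integrals vanish. Its value at $0$ is nonzero, with sign $(-1)^{\operatorname{rk}_FM}$.

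**(b)** The function $(-1)^{\operatorname{rk}_FM}\hat q_{x,\mathsf T}$ is a positive multiple of the inflation of
$$X_s+X_n\longmapsto|\mathsf C(\mathsf k)|^{-1}\sum_{g\in\mathsf M_x(\mathsf k),\ {}^g\mathsf T\subset\mathsf C}Q^{\mathsf C}_{{}^g\mathsf T}(X_n),\qquad\mathsf C=\operatorname{Cent}(X_s).$$
This is the function-level form of the fact that the Fourier transform exchanges the Springer and Grothendieck–Springer sheaves. See [Le, §6.2], and [Sh] for the identification of Green functions over all finite fields.

**(c)** Let $M$ be quasi-split, and call a cuspidal function *stable* if its regular orbital integrals are constant on stable classes. The Fourier transform preserves this property. Indeed, the property means orthogonality, for the elliptic inner product, to all cuspidal functions with vanishing stable orbital integrals. The Fourier transform preserves that space [W2] and that inner product [W1].

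**Lemma 6.1.** *Let $x_0$ be a vertex of the building of $M$ that is special over $F^{\rm ur}$. Let $f=\sum c_{x,\mathsf T}\,q_{x,\mathsf T}$ be a nonempty finite sum with positive coefficients. If $f$ is stable, then one of its vertices is $M(F)$-conjugate to $x_0$.*

*Proof.* The existence of $x_0$ makes $M$ quasi-split [K, Appendix G]. We use induction on $\dim M$. For a torus there is nothing to prove.

Choose a pair occurring in $f$ and lift it to a maximally unramified elliptic torus $T_1$. This torus has a stable conjugate $T_0$ with vertex $x_0$ [K1, Lemmas 3.4.4, 3.4.12].

Choose $X_1\in\mathfrak t_1(F)$ of depth zero with noncentral reduction. Average it over the Weyl group of the roots vanishing on that reduction, a group of order prime to $p$. Then every root value of $X_1$ is zero or a unit. Let $X_0\in\mathfrak t_0(F)$ correspond to $X_1$. The centralizers $M_0$ and $M_1$ of these elements are proper subgroups of $M$ and are inner forms of each other. The vertex $x_0$ remains special for $M_0$ over $F^{\rm ur}$.

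Let $Y\in(\mathfrak m_i)_{0+}$ be regular elliptic. If $X_i+Y\in\mathfrak m_{z,0}$, then $z$ lies in the building of $M_i$ [KM, §2.3]. In that case $\bar X_i+\bar Y$ is the Jordan decomposition of the reduction, and $\operatorname{Cent}(\bar X_i)=(\mathsf M_i)_z$. Write the orbital integral as a sum over vertices and apply (b). This gives
$$O^M_{X_i+Y}(\hat f)=\pm\,O^{M_i}_Y(f_i),\tag{6.1}$$
with a sign independent of $Y$. Here $f_i$ is a sum of functions $q_{z,\mathsf T'}$ on $\mathfrak m_i$ with positive coefficients. It runs over the classes of pairs for $M_i$ that are $M(F)$-conjugate to a pair in $f$.

The sum $f_1$ is nonempty, so $f_1(0)\ne0$ by (a). By the density of regular orbital integrals [HC], $f_1$ has a nonzero elliptic orbital integral. Elliptic elements transfer from $\mathfrak m_1$ to $\mathfrak m_0$, and $\hat f$ is stable by (c). So (6.1) shows that $f_0$ is nonempty and stable. Apply the induction hypothesis to $f_0$. ∎

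**Proposition 6.2.** *Let $D=\sum_{\pi\in\Pi_\varphi(G)}a_\pi\Theta_\pi$, with $a_\pi\ge0$ not all zero. If $D$ is stable on $G_{0+}$, then $a_{\pi_{\mathfrak w}}>0$.*

*Proof.* We use induction on $d$.

*The case $d\ge1$.* The function $\Phi_D$ is stable and supported over $\mathfrak c_\Gamma$. It is nonzero, since a positive combination of characters cannot vanish near 1. By Lemma 5.2, every regular stable class over $\mathfrak c_\Gamma$ meets $U_{\Gamma_{\mathfrak w}}$. So the restriction of $\Phi_D$ to this set is nonzero.

By Proposition 4.3, this restriction is $\Phi_{D'}$, where
$$D'=\sum_{\pi'\in\Pi_{\varphi^{d-1}}(G'_{\mathfrak w})}c_{\pi'}\,a_{\mathrm{Yu}(\pi')}\,\Theta_{\pi'},\qquad c_{\pi'}>0 .$$
The set $U_{\Gamma_{\mathfrak w}}$ is stably invariant, so $\Phi_{D'}$ is stable. Hence $D'$ is stable on $(G'_{\mathfrak w})_{0+}$. By induction, $D'$ involves the $\mathfrak w'$-generic member. Now apply Proposition 5.3.

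*The case $d=0$.* After twisting, assume that the depth is zero. Let $\pi\in[\pi_j]$, identify $S$ with $jS$, and let $x$ be its vertex. Take reductive quotients $\mathsf S\subset\mathsf G_x$ in $G_{\rm sc}$. On elliptic elements of $G_{0+}$, the character $\Theta_\pi$ is a positive combination of orbital integrals of characters of constituents of $\pm R_{\mathsf S}^{\mathsf G_x}(\theta)$.

We claim that $S_{\rm ad}(F)$ permutes these constituents transitively. Let $\Omega_x$ be the stabilizer of $\theta$ in the rational Weyl group of $\mathsf S$ in $\mathsf G_x$. By [K, Proposition 2.3.2], the constituents form a torsor under the character group of $\Omega_x$. An element $t\in S_{\rm ad}(F)$ acts through the character $w\mapsto\theta(wtw^{-1}t^{-1})$. So we must show that no $w\ne1$ is killed by all these characters.

This assertion about $w$ is unchanged by stable conjugation of $(S,\theta)$. We may therefore check it when the vertex is absolutely special. There the reductive quotient of $G_{\rm ad}$ is adjoint, since its simple roots are the simple relative roots over $F^{\rm ur}$ [K, Appendix G]. So $S_{\rm ad}(F)$ surjects onto $\mathsf S_{\rm ad}(\mathsf k)$, and the assertion is [K, Lemma 2.2.1(3)]. This proves the claim.

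Being stable, $D$ is $G_{\rm ad}(F)$-invariant on $G_{0+}$. Average it over $G_{\rm ad}(F)$. By the claim, each constituent may then be replaced by a positive multiple of the whole Deligne–Lusztig representation. On unipotent elements its character is $(-1)^{\operatorname{rk}_FG_{\rm sc}}Q_{\mathsf S}$. Hence, up to this common sign, $D$ is given on elliptic elements by the orbital integrals of a stable function as in Lemma 6.1, with $M=G_{\rm sc}$.

Apply that lemma with $x_0$ absolutely special. It shows that some $\pi$ with $a_\pi>0$ has an absolutely special vertex. By (G0), this $\pi$ is generic for some Whittaker datum. Thus $c_{\mathcal N}(D)>0$ for some regular nilpotent orbit $\mathcal N$. The group $G_{\rm ad}(F)$ is transitive on these orbits, so the same holds for the orbit attached to $\mathfrak w$. Therefore $a_{\pi_{\mathfrak w}}>0$. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** By (2.2) we may assume $\Pi_\varphi=\Pi^{\rm FS}_\varphi$. By Propositions 3.2(2) and 6.2, every Hecke orbit in this set contains $\pi_{\mathfrak w}$. So there is only one orbit. By (2.1) and (5.1),
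$$\sum_{\pi\in\Pi_\varphi(G)}\Big(\frac{\deg\pi}{\deg\pi_{\mathfrak w}}\Big)^2=\sum_{\pi\in\Pi_\varphi(G)}\delta(\pi)^2=|\bar S_\varphi|.$$
Proposition 3.2 now gives (1) and (4). Lemma 3.1 and monoidality give (3).

For (2), let $\mathcal W\in\mathcal D$ be the summand of the compactly induced Gelfand–Graev representation attached to $\mathfrak w$. It is compact, because it is finitely generated in each of finitely many blocks [BH]. The complex $R\operatorname{Hom}(\mathcal W,\pi)$ is $\mathbb C$ in degree zero for $\mathfrak w$-generic $\pi$, and is zero for the other members. So the fibre of $\mathcal W$ at $\varphi$ is $\pi_{\mathfrak w}$.

Our hypothesis is preserved by unramified twists. Hence, by (1), the $R$-linear functor $\mathcal E\mapsto\mathcal E*\mathcal W$ is an equivalence on the fibre over every closed point of $\operatorname{Spec}R$. On both sides, Hom complexes between compact objects have bounded, finitely generated cohomology over $R$, and they commute with base change. By Nakayama's lemma the functor is fully faithful.

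For essential surjectivity, fix $b$. Choose $V$ on which $\widehat Z$ acts by $\kappa(b)$ and which contains every irreducible $\rho$ with that central character. By (1), $T_V\mathcal W$ has nonzero fibre at every irreducible representation of $G_b(F)$ in $\mathcal D$. A perfect complex with full support over an Azumaya algebra with noetherian centre generates the derived category. This proves (2).

For (5), the packet is finite and its members are induced from compact open subgroups. Choose $N$ so that all the inducing characters take values in $\mathbb Q(\mu_N)$. If $\ell\equiv-1\pmod N$, a Frobenius element of $\operatorname{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ sends each member $\pi$ to $\pi^\vee$.

Forget the Weil actions. Then this Galois conjugation commutes with $T_V$, since the Satake sheaves are defined over $\mathbb Q_\ell$. Verdier duality also commutes with $T_V$ [FS, Theorem IX.2.2]. So if $\pi'[n]$ occurs in $T_V\pi$, then both $\pi'^\vee[n]$ and $\pi'^\vee[-n]$ occur in $T_V\pi^\vee$. The parameter of $\pi^\vee$ is again discrete, so Proposition 3.2(1) forces $n=0$. ∎

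**Proof of Theorem A(2) and (3).** Take $(G^0,\pi^0)$ from A(1). The group $G^0$ satisfies our standing hypotheses, and $\varphi^0$ is maximally unramified for $G^0$. Apply Theorem B(1) to $G^0$ and any Whittaker datum for which $\pi^0$ is generic. It shows that $\rho\mapsto\rho*\pi^0$ is, up to shifts, a bijection
$$\operatorname{Irr}(S_\varphi)=\operatorname{Irr}(S_{\varphi^0})\to\Pi_{\varphi^0}.$$
Compose it with $\mathrm{Yu}$.

The pair $(G^0,\pi^0)$ is determined by $\mathfrak w$ up to conjugacy. The identification $S_{\varphi^0}=S_\varphi$ is canonical up to an inner automorphism. The spectral action and $\mathrm{Yu}$ are canonical. This gives independence of choices and naturality.

The map $B(G^0)_{\rm bas}\to B(G)_{\rm bas}$ is restriction of characters to $\widehat Z$, which gives the assertion about $\kappa(b)$. Finally, (2.1) and (5.1), applied to both groups, give
$$\frac{\deg\pi_\rho}{\deg\pi_{\mathfrak w}}=\delta(\pi_\rho)=\delta(\rho*\pi^0)=\frac{\deg(\rho*\pi^0)}{\deg\pi^0}=\dim\rho.\qquad∎$$

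**Proof of Theorem C.** By [CF], every member of $\Pi_\varphi$ has a discrete Fargues–Scholze parameter, so §3 applies to it. Put $A=\sum\delta(\pi)\pi$. Stability, formula (2.3), and linear independence on the elliptic set give $T_VA=\dim V\cdot A$ in the Grothendieck group.

All shifts are even by Proposition 3.2(1), so there is no cancellation. Hence $\Pi_\varphi$ is a union of Hecke orbits. Each of them contains $\pi_{\mathfrak w}$ by Propositions 3.2(2) and 6.2, so there is only one. The last assertion is Proposition 3.2(2). ∎
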